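\documentclass[a4paper,leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\K}{\mathcal K}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Calder\'on--Zygmund capacities on metric spaces]{On weak type inequalities and the semiadditivity of Calder\'on--Zygmund capacities on arbitrary metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Modified Hardy--Littlewood maximal operators were introduced in order to develop the non-doubling theory of singular integrals on arbitrary metric spaces. We show that a culminating result of that theory, Tolsa's theorem on analytic capacity, holds in the same generality. Consider any separable metric space and any finite family of Calder\'on--Zygmund kernels closed under transposition. We prove that the capacity defined by distributions with bounded potentials is comparable to the one defined by positive measures, is countably semiadditive, and satisfies a weak type $(1,1)$ inequality for maximal singular integrals. No doubling condition is assumed, and the constants do not depend on the space. In $\mathbb R^d$ we obtain semiadditivity for the capacities associated with all homogeneous elliptic operators with constant complex coefficients.
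\end{abstract}

\thanks{\textit{Key words:} modified maximal operators; weak type inequalities; non-doubling metric measure spaces; $Tb$ theorem; semiadditivity of capacity.}
\maketitle

\section{Introduction}

Let $(X,\rho)$ be a separable metric space. We write $B(x,r)$ and $\overline B(x,r)$ for open and closed balls, and $kB(x,r)=B(x,kr)$. All measures are Borel, and $\|\xi\|$ is the total variation of $\xi$. For a measure $\mu$ that is finite on balls, the \emph{modified maximal operator}
\[
M_k^{\rm c}f(x)=\sup_{r>0}\frac1{\mu(B(x,kr))}\int_{B(x,r)}|f|\,d\mu
\]
is of weak type $(1,1)$ whenever $k\ge2$, whatever the space \cite{NTV1,Sa,St}. Kosz \cite{Ko} described the wide variety of mapping properties that are possible for smaller $k$.

The universal inequality was devised by Nazarov, Treil and Volberg \cite{NTV1} for the following situation. Fix $n>0$ and $\alpha\in(0,1]$. Suppose that
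\begin{equation}\label{growth}
\mu(B(x,r))\le r^n,\qquad x\in X,\ r>0.
\end{equation}
Then the maximal function $\mathcal M\xi(x)=\sup_{r>0}r^{-n}|\xi|(B(x,r))$ satisfies $\mathcal M(f\mu)\le k^nM_k^{\rm c}f$ on the support of $\mu$. Call a complex function $K(x,y)$, $x\ne y$, a \emph{standard kernel} if both $K$ and its transpose $K^*(x,y)=K(y,x)$ satisfy
\[
|K(x,y)|\le\frac1{\rho(x,y)^n},\qquad
|K(x,y)-K(x',y)|\le\frac{\rho(x,x')^\alpha}{\rho(x,y)^{n+\alpha}}\quad\text{if }\rho(x,x')\le\tfrac12\rho(x,y).
\]
Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Put $K_0=K$ and, for $t>0$,
\[
K_t(x,y)=K(x,y)\chi\Big(\frac{\rho(x,y)}t\Big),\quad K_t\xi(x)=\int K_t(x,y)\,d\xi(y),\quad K_\sharp\xi=\sup_{t>0}|K_t\xi|.
\]
We say that $K$ is \emph{bounded on $L^2(\mu)$}, with norm at most $\Lambda$, if this is true of all the operators $f\mapsto K_t(f\mu)$, $t>0$. By means of $M_3^{\rm c}$ it was proved in \cite{NTV1} that, on any $X$, boundedness on $L^2(\mu)$ implies the weak type $(1,1)$ of $K_\sharp$.

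The same authors remarked in \cite[p.~153]{NTV2} that a more or less complete theory should be available on abstract metric spaces. Its deeper parts, however, have relied on the geometry of the space. The $Tb$ theorem of Hyt\"onen and Martikainen \cite{HM} and the recent local $Tb$ theorems of Merlo, Mourgoglou and Puliatti \cite{MMP} concern geometrically doubling spaces. The $Tb$ theorems for suppressed kernels \cite{NTV3,FV} are Euclidean. On general bounded spaces a restricted $T1$ theorem was obtained by Bramanti \cite{Br}. The main motivation for the whole theory was analytic capacity, and Tolsa \cite{To2} finally proved that this capacity is comparable to its version defined by positive measures, and hence semiadditive. Analogues were found by Volberg \cite{Vo} for Lipschitz harmonic capacity and by Prat \cite{Pr} for signed Riesz kernels. To our knowledge, such results have been proved only for particular kernels on $\mathbb R^d$.

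Our main result, Theorem~\ref{T2}, is Tolsa's theorem for arbitrary standard kernels on an arbitrary separable metric space. In Section~2 the measure is fixed, and we prove the $Tb$ theorem that is needed. In Section~3 the measure varies, and we study capacities. The only result of Calder\'on--Zygmund theory that we quote is the weak type theorem of \cite{NTV1}. We always impose the same conditions on a kernel and on its transpose, which is no restriction for symmetric or antisymmetric kernels. One-sided conditions are not treated.

We write $A_1\lesssim A_2$, or $A_1=O(A_2)$, if $|A_1|\le CA_2$ with $C$ depending only on $n$, $\alpha$ and the parameters indicated in each section. The symbol $\simeq$ denotes a two-sided estimate. Constant factors in \eqref{growth} or in the kernel estimates can be removed by rescaling, and we do so without comment. Directly from the definitions,
\begin{equation}\label{Kt}
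\begin{gathered}
|K_t(x,y)|\lesssim(t+\rho(x,y))^{-n},\\
|K_t(x,y)-K_t(x,y')|\lesssim\frac{\rho(y,y')^\alpha}{(t+\min\{\rho(x,y),\rho(x,y')\})^{n+\alpha}}.
\end{gathered}
\end{equation}
Suppose that $|\xi|(B(x,s))\le\theta s^n$ for all $s\ge t$. Summing over dyadic annuli gives
\begin{equation}\label{tail}
\int\frac{t^\alpha}{(t+\rho(x,y))^{n+\alpha}}\,d|\xi|(y)\lesssim\theta .
\end{equation}
If, moreover, $\rho(x,x')\le20t$, and $w\colon X\to[0,1]$ vanishes on $B(x',t/20)$ and equals $1$ outside $B(x,20t)$, then
\begin{equation}\label{comp}
\int K(x',y)w(y)\,d\xi(y)=K_t\xi(x)+O(\theta).
\end{equation}
Indeed, both integrands are $O(t^{-n})$ on $B(x,40t)$, and outside this ball their difference is controlled by \eqref{tail}.

We now describe a way of enlarging the space, which will be used several times. It is a geometric form of the suppressed kernels of \cite{NTV3}. Let $D=\lceil n\rceil$ and $\wh X=X\times\mathbb R^D$, and set
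\[
\wh\rho((x,v),(y,w))=\max\{\rho(x,y),|v-w|\},\qquad \wh K((x,v),(y,w))=K_{|v|+|w|}(x,y).
\]
We identify $X$ with $X\times\{0\}$, so that $\wh K$ extends $K$. Where $\wh K\neq0$ we have $\rho(x,y)>|v|+|w|$, and hence $\wh\rho=\rho$. Also, the partial derivatives of $\chi(r/s)$ in $r$ and $s$ are $O(1/r)$. Consequently $\wh K$ is a standard kernel on $\wh X$, up to a constant factor. As a first application we put the theorem of \cite{NTV1} in the form that we need.

\begin{proposition}\label{P1}
Let $\mu$ be a finite measure satisfying \eqref{growth}, and let $K$ be a standard kernel bounded on $L^2(\mu)$ with norm at most $\Lambda$. Then, for every complex measure $\xi$ on $X$ and every $s>0$,
\[
\mu(\{\mathcal M\xi+K_\sharp\xi>s\})\le C(n,\alpha,\Lambda)\,\|\xi\|/s .
\]
\end{proposition}

\begin{proof}
The estimate for $\mathcal M\xi$ follows from the $5r$-covering lemma. For $K_\sharp\xi$ with $\xi=f\mu$, $f\in L^1(\mu)$, it is the theorem of \cite{NTV1}, since our truncations are averages of sharp ones.

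For general $\xi$ fix $\varepsilon>0$, and let $\eta$ be the normalized Lebesgue measure on $\{|v|<\varepsilon/4\}$. If $\tau>0$ is small, then $\mu'=(\mu+\tau|\xi|)\otimes\eta$ satisfies \eqref{growth} on $\wh X$ with constant $2$. On the support of $\mu'$ the extension of the kernel $K_\varepsilon$ equals $K_\varepsilon(x,y)$. This is a bounded function, so for small $\tau$ the corresponding operator has norm at most $\Lambda+1$ on $L^2(\mu')$. Applying the quoted theorem to $f=d\xi/d(\mu+\tau|\xi|)$, we get the estimate for $\sup_{t\ge2\varepsilon}|K_t\xi|$. Now let $\varepsilon\to0$.
\end{proof}

\section{Results for a single measure}

In this section we prove a $Tb$ theorem of the kind introduced in \cite{NTV3}, where only the mean value of $b$ is assumed to be non-zero.

\begin{theorem}\label{T1}
Let $\sigma$ be a finite measure satisfying \eqref{growth} on a separable metric space $X$. Let $|b|\le1$ and $|\int b\,d\sigma|\ge\delta\|\sigma\|>0$. Then there is a Borel set $G$ with $\sigma(G)\ge\delta\|\sigma\|/4$ and the following property. Every standard kernel $K$ such that
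\[
K_\sharp(b\sigma)\le\Lambda\quad\text{and}\quad K^*_\sharp(b\sigma)\le\Lambda\qquad\text{on }\operatorname{supp}\sigma
\]
is bounded on $L^2(\sigma|_G)$, with norm at most $C(n,\alpha,\delta,\Lambda)$.
\end{theorem}

The proof is given in Section~2.3. No system of dyadic cubes is available, so we use random partitions whose cells need not contain any ball. Regularity is recovered by averaging over the partitions. Throughout the section $X=\operatorname{supp}\sigma$, the norm of $L^2(\sigma)$ is denoted by $\|\cdot\|_2$, and constants may depend on $\delta$ and $\Lambda$.

\subsection{Generations and random partitions}
As in Tolsa's Littlewood--Paley theory \cite{To1}, scales are measured by a potential. For a large constant $\kappa=\kappa(n,\alpha)\ge1$ put
\[
I(x,r)=\int\frac{d\sigma(y)}{(r+\rho(x,y))^n},\qquad r_j(x)=\inf\{r>0\colon I(x,r)\le\kappa j\},\quad j\ge1,
\]
and $r_0=\infty$. Then $r_1\le\|\sigma\|^{1/n}$. We have $I(x,r_j(x))\le\kappa j$, with equality if $r_j(x)>0$. For $l\ge0$ define
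\[
S_l(x)=\{y\colon r_{l+1}(x)<\rho(x,y)\le r_l(x)\},\qquad R_lf(x)=\int_{S_l(x)}\frac{f(y)}{\rho(x,y)^n}\,d\sigma(y).
\]

\begin{lemma}\label{L1}
The functions $r_j$, $j\ge1$, are $1$-Lipschitz, and $r_{j+1}\le r_j/2$. Moreover, $R_l1\lesssim1$ and $\|R_lf\|_2\lesssim\|f\|_2$, uniformly in $l\ge0$.
\end{lemma}

\begin{proof}
The first claim follows from $I(x',r+\rho(x,x'))\le I(x,r)$. By \eqref{tail} we have $I(x,r/2)-I(x,r)\lesssim1$, which gives the second claim if $\kappa$ is large.

Write $s=r_{l+1}(x)$, $r=r_l(x)$ and $\rho=\rho(x,y)$. On $S_l(x)$ we have $\rho^{-n}\le2^n(s+\rho)^{-n}$. Thus $R_01\le2^n\kappa$, and for $l\ge1$ and $r>0$,
\[
2^{-n}R_l1(x)\le I(x,s)-I(x,r)+r^{-n}\sigma(\overline B(x,r))\le\kappa+1 .
\]
If $y\in S_l(x)$ and $x\in S_{l'}(y)$, then $r_{l+1}(y)<2\rho$. Hence $r_{l+2}(y)<\rho$, that is, $l'\le l+1$. By symmetry $|l-l'|\le1$. Therefore $R_l^*1\lesssim1$, and Schur's test applies.
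\end{proof}

The next construction uses correlated sampling, as in \cite{KT}. Random partitions of metric spaces were applied to maximal inequalities by Naor and Tao \cite{NT}.

\begin{lemma}\label{L2}
There are random partitions $\mathcal P_j$, $j\ge1$, of $X$ into Borel sets, each refining the previous one and having only countably many cells that are not singletons, such that the cell $Q_j(x)\in\mathcal P_j$ containing $x$ satisfies
\begin{enumerate}[label={\normalfont(\alph*)}]
\item $Q_j(x)\subset\overline B(x,r_j(x))$,
\item $\mathbb P(Q_j(x)\ne Q_j(x'))\lesssim2^{j-l}$ whenever $\rho(x,x')\le r_l(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\ge1$ let
\[
k_i(x,y)=\big((r_{i+1}(x)+\rho(x,y))^{-n}-(r_i(x)/4)^{-n}\big)_+
\]
if $r_{i+1}(x)>0$, and $k_i(x,y)=0$ otherwise. Assume that $s=r_{i+1}(x)>0$, and write $r=r_i(x)$, $\rho=\rho(x,y)$. Considering $\rho\le r$ and $\rho>r$ separately, we see that
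\[
(s+\rho)^{-n}-(r+\rho)^{-n}\le k_i(x,y)+Cr(r+\rho)^{-n-1}.
\]
The left side has integral $\kappa$. By \eqref{tail}, $\int k_i(x,\cdot)\,d\sigma\ge1$ if $\kappa$ is large.

If $t=\rho(x,x')\le s/4$, then $k_i(x,\cdot)$ and $k_i(x',\cdot)$ vanish outside $B(x,r)$, and by Lemma~\ref{L1} they differ by $O(t(s+\rho)^{-n-1})$. Hence
\begin{equation}\label{TV}
\int|k_i(x,\cdot)-k_i(x',\cdot)|\,d\sigma\lesssim t/s .
\end{equation}

For each $i$ take a Poisson process of points $(y,u,\tau)\in X\times(0,\infty)^2$ with intensity $d\sigma\,du\,d\tau$. The $i$-th \emph{label} of $x$ is the point of this process with the least $\tau$ among those satisfying $u<k_i(x,y)$, provided that there is a unique such point. Two different points lie in the same cell of $\mathcal P_j$ if their $i$-th labels exist and coincide for all $i\le j$. This relation is jointly measurable in the two points and the outcome, and there are only countably many labels.

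If $x$ and $x'$ have the same $j$-th label, then
\[
\rho(x,x')\le\tfrac14\big(r_j(x)+r_j(x')\big)\le\tfrac12r_j(x)+\tfrac14\rho(x,x'),
\]
which gives (a). In (b) we may assume that $l\ge j+3$ and $x\ne x'$. For $i\le j$ the $i$-th labels differ with probability
\[
\frac{\int|k_i(x,\cdot)-k_i(x',\cdot)|\,d\sigma}{\int\max\{k_i(x,\cdot),k_i(x',\cdot)\}\,d\sigma}\lesssim\frac{r_l(x)}{r_{i+1}(x)}\lesssim2^{i-l},
\]
by \eqref{TV}. It remains to sum over $i$.
\end{proof}

\subsection{Averaged martingales}
Let $E_jf(x)$ be the mean of $f$ over $Q_j(x)$ if $\sigma(Q_j(x))>0$, and let $E_jf(x)=f(x)$ otherwise. This is the conditional expectation with respect to the $\sigma$-algebra $\mathcal F_j$ generated by the cells of positive measure and the Borel subsets of the rest of $X$. These $\sigma$-algebras increase. By Lemma~\ref{L2}(a), $E_jf\to f$ uniformly for bounded Lipschitz $f$. Hence $E_jf\to f$ in norm and almost everywhere for every $f\in L^2(\sigma)$.

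Put $\Delta_j=E_{j+1}-E_j$. If each $F_j$ is $\mathcal F_j$-measurable, then we have Carleson's inequality
\begin{equation}\label{Carl}
\sum_{j\ge1}\|F_j\Delta_jW\|_2^2\le\|W\|_\infty^2\,\big\|\sup_j|F_j|\big\|_2^2 .
\end{equation}
To see this, write $\max_{i\le j}|F_i|^2$ as the sum of its increments and use $E_i\sum_{j\ge i}|\Delta_jW|^2\le\|W\|_\infty^2$.

We denote by $\mathbb E$ the expectation over the partitions, and apply it to martingales adapted to $b$ in the sense of \cite{CJS}.

\begin{lemma}\label{L3}
There is a Borel set $G$ with $\sigma(G)\ge\delta\|\sigma\|/4$ and the following property. For each bounded $f$ vanishing outside $G$ there are uniformly bounded random functions $u_j$, $j\ge1$, with $u_j$ being $\mathcal F_j$-measurable, such that $v_j=u_{j+1}-u_j$ and $h_j=\mathbb Eu_j$ satisfy:
\begin{enumerate}[label={\normalfont(\arabic*)}]
\item for every outcome, $E_j(bv_j)=0$, $v_j=0$ where $|E_jb|<\delta/2$, and $\sum_j\|v_j\|_2^2\lesssim\|f\|_2^2$;
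\item $bh_j\to f$ in $L^2(\sigma)$, and $\|\sup_j|h_j|\|_2\lesssim\|f\|_2$;
\item there are functions $a_i\ge0$ with $\sum_i\|a_i\|_2^2\lesssim\|f\|_2^2$ such that, for $x,y$ outside a null set and $\rho(x,y)\le r_l(x)$,
\[
|h_j(x)-h_j(y)|\lesssim\sum_{i=1}^j2^{-(l-i)_+/2}\big(a_i(x)+a_i(y)\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be the random set where $|E_jb|\ge\delta/2$ for all $j$. Splitting $X\setminus Z$ according to the first $j$ at which this fails, we get $|\int_{X\setminus Z}b\,d\sigma|\le\delta\|\sigma\|/2$. Thus $\sigma(Z)\ge\delta\|\sigma\|/2$. Put $p(x)=\mathbb P(x\in Z)$ and $G=\{p\ge\delta/4\}$. Since $\int p\,d\sigma\ge\delta\|\sigma\|/2$, the set $G$ has the required measure.

Set $f'=f\mathbf 1_Z/p$ on $G$ and $f'=0$ elsewhere. Then $\mathbb Ef'=f$ and $|f'|\lesssim|f|$. The function $\psi(z)=\bar z/\max\{|z|,\delta/2\}^2$ is bounded and Lipschitz, and equals $1/z$ for $|z|\ge\delta/2$. Define
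\[
u_j=\psi(E_jb)\,E_jf'.
\]
On the $\mathcal F_j$-measurable set $\{|E_jb|<\delta/2\}$ the function $f'$ vanishes, and so do $u_j$ and $u_{j+1}$. It follows that $E_j(bu_j)=E_jf'$, whence $E_j(bv_j)=0$. Moreover,
\[
|v_j|\lesssim|\Delta_jf'|+|E_jf'||\Delta_jb|,
\]
so \eqref{Carl} and Doob's inequality complete the proof of (1). Since $|b|\ge\delta/2$ almost everywhere on $Z$, we have $bu_j\to f'$ almost everywhere. Bounded convergence and Doob's inequality give (2).

Finally, put $u_0=0$ and $a_i=(\mathbb E|u_i-u_{i-1}|^2)^{1/2}$. The function $u_i-u_{i-1}$ is constant on those cells of $\mathcal P_i$ that have positive measure or are singletons. By Fubini's theorem, almost every $x$ lies almost surely in such a cell. By the Cauchy--Schwarz inequality, the values of $\mathbb E(u_i-u_{i-1})$ at $x$ and $y$ then differ by at most
\[
\mathbb P(Q_i(x)\ne Q_i(y))^{1/2}\big(a_i(x)+a_i(y)\big).
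\]
Now (3) follows from Lemma~\ref{L2}(b).
\end{proof}

\subsection{Proof of Theorem 1}
Take $G$ from Lemma~\ref{L3} and fix $\varepsilon>0$. Put $Tf=K_\varepsilon(f\sigma)$, $T^*f=K^*_\varepsilon(f\sigma)$ and $V=Tb$, so that $|V|\le\Lambda$. Write $\langle f,g\rangle=\int fg\,d\sigma$. Let $f$ and $g$ be bounded functions vanishing outside $G$, with $\|f\|_2=\|g\|_2=1$. We must show that $|\langle Tf,g\rangle|\lesssim1$.

Let $h_j$ and $a_i$ be associated with $f$ by Lemma~\ref{L3}, and let $g_j$ be the analogue of $h_j$ for $g$. As $K_\varepsilon$ is a bounded function, $\langle Tf,g\rangle$ is the limit as $J\to\infty$ of
\begin{equation}\label{tele}
\langle T(bh_1),bg_1\rangle+\sum_{j<J}\langle T(bh_{j+1}),b(g_{j+1}-g_j)\rangle+\sum_{j<J}\langle T^*(bg_j),b(h_{j+1}-h_j)\rangle .
\end{equation}
The sets $S_l(x)$, $l\ge0$, cover $X\setminus\{x\}$. Hence Lemma~\ref{L3}(3) gives
\[
|T(bh_1)-h_1V|\lesssim\sum_{l\ge0}2^{-l/2}(a_1+R_la_1),
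\]
and the first term of \eqref{tele} is $O(1)$ by Lemma~\ref{L1}. For the two sums, by symmetry and Fubini's theorem, it suffices to prove for each fixed outcome that
\begin{equation}\label{goal}
\sum_j|\langle T(bH_j),bv_j\rangle|\lesssim1 .
\end{equation}
Here $v_j$ are the differences associated with $g$, and either $H_j=h_j$ for all $j$ or $H_j=h_{j+1}$ for all $j$.

Put $F_j=E_jH_j$ and
\[
e_j(x)=\int\min\Big\{1,\frac{r_j(x)}{\rho(x,y)}\Big\}^\alpha\,\frac{|H_j(y)-H_j(x)|}{\rho(x,y)^n}\,d\sigma(y).
\]
On $S_l(x)$ the minimum is $O(2^{-(j-l)_+})$. By Lemmas~\ref{L1} and~\ref{L3}(3),
\[
\|e_j\|_2\lesssim\sum_{i\le j+1}\sum_{l\ge0}2^{-\alpha(j-l)_+-(l-i)_+/2}\|a_i\|_2\lesssim\sum_{i\le j+1}2^{-\alpha(j-i)/3}\|a_i\|_2 .
\]
By Lemmas~\ref{L2}(a) and~\ref{L3}(3) we also have $|H_j-F_j|\lesssim\sum_{i\le j+1}2^{-(j-i)/2}(a_i+E_ja_i)$. Young's inequality for sequences now gives
\begin{equation}\label{errors}
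\sum_j\big(\|e_j\|_2^2+\|H_j-F_j\|_2^2\big)\lesssim1 .
\end{equation}

The function $v_j$ vanishes outside the cells of $\mathcal P_j$ of positive measure. Let $Q$ be such a cell, let $\ell$ be its diameter and let $c$ be the value of $F_j$ on $Q$. Pick $x_Q\in Q$ and put $B_Q=B(x_Q,3\ell)$. For $x\in Q$ we have $0<\ell\le2r_j(x)$, and
\begin{align*}
T(bH_j)(x)-cV(x)={}&\int_{B_Q}K_\varepsilon(x,y)\big(H_j(y)-H_j(x)\big)b(y)\,d\sigma(y)\\
&+\big(H_j(x)-c\big)\int_{B_Q}K_\varepsilon(x,y)b(y)\,d\sigma(y)\\
&+\int_{X\setminus B_Q}\big(K_\varepsilon(x,y)-K_\varepsilon(x_Q,y)\big)\big(H_j(y)-c\big)b(y)\,d\sigma(y)+C_Q,
\end{align*}
where $C_Q$ does not depend on $x$. The second integral is $O(1)$, by the bound on $V$ and by \eqref{comp} with $t=\max\{\varepsilon,\ell\}$. Using \eqref{Kt} and \eqref{tail} for the other two integrals, we obtain
\[
T(bH_j)=F_jV+C_Q+O(e_j+|H_j-F_j|)\qquad\text{on }Q.
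\]
The constant $C_Q$ does not contribute to \eqref{goal}, since $\int_Qbv_j\,d\sigma=0$. The error terms contribute $O(1)$, by \eqref{errors} and Lemma~\ref{L3}(1).

It remains to consider $F_jV$. The function $c_j=\psi(E_jb)E_j(Vb)$ is $\mathcal F_j$-measurable and is $O(1)$. Where $v_j\ne0$ it satisfies $E_j(Vb)=c_jE_jb$. Therefore
\[
\langle F_jV,bv_j\rangle=\langle F_j(V-c_j)b,v_j\rangle=\big\langle F_j\big(\Delta_j(Vb)-c_j\Delta_jb\big),v_j\big\rangle .
\]
Since $|F_j|\le E_j(\sup_i|h_i|)$, Doob's inequality and Lemma~\ref{L3}(2) give $\|\sup_j|F_j|\|_2\lesssim1$. By \eqref{Carl} these terms also contribute $O(1)$. This proves \eqref{goal}, and Theorem~\ref{T1} follows. \qed

\section{Results for varying measures}

Let $\K$ be a finite family of standard kernels on $X$ such that $K^*\in\K$ whenever $K\in\K$. In this section constants depend only on $n$, $\alpha$ and the cardinality of $\K$.

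Let $\mathcal H$ be the space of bounded $\alpha$-H\"older functions on $X$. A \emph{bump on $B(x,r)$} is a complex function $\varphi$ that vanishes outside this ball and satisfies
\[
|\varphi|\le1,\qquad|\varphi(y)-\varphi(y')|\le(\rho(y,y')/r)^\alpha .
\]
Linear functionals on $\mathcal H$ play the role of distributions. Such a functional $\nu$ is \emph{carried by} a compact set $E$ if $\nu(\varphi)=0$ whenever $\varphi$ vanishes near $E$. It is \emph{admissible} if
\begin{itemize}
\item $|\nu(\varphi)|\le r^n$ for every bump $\varphi$ on a ball of radius $r$,
\item $|\nu(K_t(x,\cdot))|\le1$ for all $K\in\K$, $x\in X$ and $t>0$.
\end{itemize}
For compact $E$ we define three capacities:
\begin{align*}
\gamma(E)&=\sup\{|\nu(1)|\colon\nu\text{ is admissible and carried by }E\},\\
\gamma_+(E)&=\sup\{\mu(E)\colon\mu\text{ is an admissible positive measure on }E\},\\
\gamma_{\rm op}(E)&=\sup\{\mu(E)\colon\mu\text{ is a positive measure on $E$ satisfying \eqref{growth},}\\
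&\hspace{3.2cm}\text{and each }K\in\K\text{ has norm at most $1$ on }L^2(\mu)\}.
\end{align*}

\begin{theorem}\label{T2}
For every compact subset $E$ of a separable metric space,
\[
\gamma(E)\simeq\gamma_+(E)\simeq\gamma_{\rm op}(E).
\]
Moreover,
\begin{enumerate}[label={\normalfont(\alph*)}]
\item if $E\subset\bigcup_{i=1}^\infty E_i$ with $E_i$ compact, then $\gamma(E)\lesssim\sum_i\gamma(E_i)$;
\item if $\xi$ is a complex measure, $K\in\K$, $s>0$ and $\mathcal M\xi+K_\sharp\xi>s$ on $E$, then $\gamma(E)\lesssim\|\xi\|/s$;
\item $E$ carries a non-zero admissible functional if and only if $\gamma_{\rm op}(E)>0$.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{T2} in Section~3.3, after some preparation in Sections~3.1 and~3.2. Applications are given in Section~3.4.

\subsection{Basic properties of admissible functionals}

\begin{lemma}\label{L4}
Let $\nu$ be admissible and carried by $F$, and let $\varphi$ be a bump on $B(z,r)$.
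\begin{enumerate}[label={\normalfont(\arabic*)}]
\item The functional $\psi\mapsto C^{-1}\nu(\varphi\psi)$ is admissible for a suitable constant $C$. In particular, $|\nu(\varphi)|\lesssim\gamma(F\cap\overline B(z,r))$.
\item If $K\in\K$ and $t+\rho(x,z)\ge2r$, then
\[
\big|\nu\big(\varphi\cdot(K_t(x,\cdot)-K_t(x,z))\big)\big|\lesssim\frac{r^\alpha\,\gamma(F\cap\overline B(z,r))}{(t+\rho(x,z))^{n+\alpha}} .
\]
\item For finitely many disjoint balls $B_i$ there are functions $\varphi_i\ge0$ such that $C^{-1}\varphi_i$ is a bump on $4B_i$ and $\sum_i\varphi_i=1$ on $\bigcup_i3B_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The new functional is carried by $F\cap\overline B(z,r)$. The product of two bumps is twice a bump on the ball of smaller radius, which gives the first admissibility condition. For $t\ge r$ the function $\varphi K_t(x,\cdot)$ is $O(r^{-n})$ times a bump on $B(z,r)$, by \eqref{Kt}. This gives the second condition for such $t$.

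For $t<r$ choose $R=2^lt\in[r,2r)$. With all kernels evaluated at $(x,\cdot)$,
\[
\varphi K_t=\varphi K_R+\varphi(x)(K_t-K_R)+\sum_{s=t,2t,\dots,R/2}(\varphi-\varphi(x))(K_s-K_{2s}).
\]
The value of $\nu$ on the first two terms is $O(1)$. The term with index $s$ is $O((s/r)^\alpha s^{-n})$ times a bump on $B(x,4s)$, so the sum also contributes $O(1)$.

(2) By \eqref{Kt}, the function in question is $O(r^\alpha(t+\rho(x,z))^{-n-\alpha})$ times a bump on $B(z,r)$. Apply (1).

(3) Order the balls $B_i=B(z_i,r_i)$ so that $r_1\ge r_2\ge\dots$. Put $\psi_i=\min\{1,(4-\rho(\cdot,z_i)/r_i)_+\}$ and $\varphi_i=\max_{j\le i}\psi_j-\max_{j<i}\psi_j$, with $\varphi_1=\psi_1$. Then $0\le\varphi_i\le\psi_i$, and $\varphi_i$ is $2/r_i$-Lipschitz.
\end{proof}

Applying (3) to a single ball, we see that $\gamma(F)\lesssim r^n$ whenever $F\subset\overline B(z,r)$. In the same way, an admissible positive measure satisfies \eqref{growth} up to a constant factor.

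\subsection{An auxiliary set function}
For a complex measure $\xi$ on $\wh X$, a point $x\in X$ and $t>0$, put
\[
U_t\xi(x)=\max\Big\{t^{-n}|\xi|(B(x,t)),\ \max_{K\in\K}|\wh K_t\xi(x)|\Big\},\qquad U\xi=\sup_{t>0}U_t\xi .
\]
Here and below, a ball appearing as the argument of a measure on $\wh X$ is taken in $\wh X$. Disjoint balls of $X$ remain disjoint in $\wh X$. For any $E\subset X$ define
\[
\beta(E)=\inf\Big\{\sum_k\|\xi_k\|\colon E\subset\bigcup_k\{U\xi_k>1\}\Big\},
\]
the infimum being over countable families. Clearly, $\beta$ is monotone and countably subadditive.

The next lemma combines a duality argument in the spirit of \cite{DO} with a covering argument from \cite[2.10.24]{Fe}.

\begin{lemma}\label{L5}
For compact $E$ we have $\beta(E)\lesssim\gamma_+(E)$.
\end{lemma}

\begin{proof}
Let $a>\gamma_+(E)$. Let $\mathcal C\subset C(E,\mathbb R)$ be the convex hull of all functions $r^{-n}\operatorname{Re}\varphi$, with $\varphi$ a bump on a ball of radius $r$, and all functions $\operatorname{Re}(\zeta K_t(x,\cdot))$, with $K\in\K$ and $|\zeta|=1$.

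Some $g\in\mathcal C$ satisfies $g>1/a$ on $E$. Otherwise we could separate $\mathcal C$ from the open convex set $\{g\colon\min_Eg>1/a\}$. This would give a probability measure $\mu$ on $E$ with $\int g\,d\mu\le1/a$ for all $g\in\mathcal C$, and then $a\mu$ would be admissible.

Note that $K_t(x,y)=\wh{K^*}(y,(x,v))$ when $|v|=t$. Hence there are finitely many balls $B_l$ of radii $r_l$, numbers $c_l\ge0$, and finitely supported measures $\xi_K$ on $\wh X\setminus X$, such that $\sum_lc_l+\sum_K\|\xi_K\|\le a$ and
\[
1<\sum_lc_lr_l^{-n}\mathbf 1_{B_l}+\sum_{K\in\K}\wh K_\sharp\xi_K\qquad\text{on }E.
\]
The set where the second sum exceeds $1/2$ has $\beta\lesssim a$ by definition.

Let $E_0$ be the set where the first sum exceeds $1/2$. For a large integer $N$ take $\lceil2Nc_lr_l^{-n}\rceil$ copies of each $B_l$. They cover $E_0$ at least $N$ times. By Vitali's lemma we can remove a disjoint subfamily whose triples cover $E_0$, and the remaining balls cover $E_0$ at least $N-1$ times. Repeating this, we obtain $N$ such subfamilies. If $N$ is large, the radii in one of them satisfy $\sum r^n\le3a$. Finally, $\beta(B(x,3r))\le(4r)^n$, as the point mass $(4r)^n\delta_x$ shows. Thus $\beta(E_0)\lesssim a$.
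\end{proof}

We come to the main step. The idea of an induction on scales in which $\nu$ is replaced by a simpler measure comes from \cite{MTV,To2}. In place of the Whitney decomposition used in \cite{To2}, we select balls on which the measures defining $\beta$ are doubling.

\begin{lemma}\label{L6}
For compact $E$ we have $\gamma(E)\lesssim\beta(E)$.
\end{lemma}

\begin{proof}
Define $\beta_\varepsilon$ like $\beta$, but with finite families and with $\sup_{t\ge\varepsilon}U_t$ in place of $U$. The functions $U_t\xi$ are lower semicontinuous, so $\beta(E)=\inf_{\varepsilon>0}\beta_\varepsilon(E)$ by compactness. Fix $\varepsilon$ and put
\[
A=\sup\{\gamma(F)/\beta_\varepsilon(F)\colon F\subset E\text{ compact and non-empty}\}.
\]
This is finite, because $\beta_\varepsilon(F)\ge\varepsilon^n$. We have to show that $A\lesssim1$.

Let $\lambda\ge1$ be a constant, to be fixed in Step~3, and put $\theta=\lambda/A$. We may assume that $\theta$ is smaller than any prescribed constant, since otherwise $A\lesssim\lambda$. Until $\lambda$ is fixed, implicit constants do not depend on it.

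Choose a compact set $F\subset E$, an admissible $\nu$ carried by $F$, and a family $(\xi_k)$ competing in the definition of $\beta_\varepsilon(F)$, such that $\xi=\sum_k|\xi_k|$ satisfies
\begin{equation}\label{extr}
|\nu(1)|\ge A\|\xi\|/2 .
\end{equation}

\emph{Step 1: selection of balls.} Let $\Theta(x,r)=r^{-n}\xi(B(x,r))$ and $\mathcal R=\{8^l\varepsilon\colon l\in\mathbb Z\}$. Call $x\in F$ \emph{dense} if $\Theta(x,r)>\theta$ for some $r\in\mathcal R$. We assign to each $x\in F$ a ball $B=B(x,r)$ such that
\begin{equation}\label{balls}
\sup_{s\ge r}\Theta(x,s)\lesssim\theta,\qquad\xi(8B)\lesssim\xi(B),\qquad\gamma(F\cap\overline B(x,4r))\lesssim A\,\xi(B).
\end{equation}
If $x$ is dense, let $r$ be the largest element of $\mathcal R$ with $\Theta(x,r)>\theta$. The first two properties follow from maximality, and
\begin{equation}\label{dense}
\gamma(F\cap\overline B(x,4r))\lesssim r^n\le A\,\xi(B)/\lambda .
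\end{equation}

Suppose that $x$ is not dense. Then $\Theta(x,s)\lesssim\theta$ for all $s>0$. Consider the non-increasing function
\[
u(r)=\max_k\,\max_{K\in\K}\,\sup_{t\ge r}|\wh K_t\xi_k(x)| .
\]
As $x\in F$ and $\theta$ is small, $u(\varepsilon)>1$. Also, $u(r)\to0$ as $r\to\infty$, and
\[
u(r)-u(8r)\lesssim\Theta(x,64r)\lesssim\theta .
\]
Hence $J=\{r\in\mathcal R\colon1/4<u(r)<1/2\}$ is a finite run of consecutive elements of $\mathcal R$, and
\[
\tfrac18\le\sum_{r\in J}\big(u(r)-u(8r)\big)\lesssim\theta+\sum_{r\in J}\Theta(x,r).
\]
If $\Theta(x,r)<\Theta(x,8r)/2$ held for all $r\in J$, the right side would be $O(\theta)$, which is impossible. So we can choose $r\in J$ with $\xi(8B)\le2\cdot8^n\xi(B)$.

To check the last part of \eqref{balls}, let $\xi_k'$ be the restriction of $\xi_k$ to $8B$. Take $y\in F\cap\overline B(x,4r)$, and choose $k$ and $t\ge\varepsilon$ with $U_t\xi_k(y)>1$. If $|\xi_k|(B(y,t))>t^n$, then $t<r$ because $\theta$ is small, and so $U_t\xi'_k(y)>1$. Otherwise $|\wh K_t\xi_k(y)|>1$ for some $K\in\K$. By \eqref{comp} at the scale $\max\{t,r\}$,
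\[
|\wh K_t(\xi_k-\xi_k')(y)|\le u(r)+O(\theta)<3/4 .
\]
In both cases $U_t(4\xi'_k)(y)>1$. Therefore
\[
\beta_\varepsilon(F\cap\overline B(x,4r))\le4\xi(8B)\lesssim\xi(B),
\]
and \eqref{balls} follows from the definition of $A$.

\emph{Step 2: discretization.} By compactness and Vitali's lemma there are finitely many disjoint selected balls $B_i=B(z_i,r_i)$ whose triples cover $F$. Write $\rho_{ij}=\rho(z_i,z_j)$, so that $\rho_{ij}\ge\max\{r_i,r_j\}$ for $i\ne j$. Take $\varphi_i$ from Lemma~\ref{L4}(3), and put
\[
m_i=\gamma(F\cap\overline B(z_i,4r_i)),\qquad\sigma=\sum_im_i\delta_{z_i},\qquad\nu'=\sum_i\nu(\varphi_i)\delta_{z_i}.
\]
Then $\nu'(X)=\nu(1)$ and
\[
|\nu(\varphi_i)|\lesssim m_i\lesssim\min\{r_i^n,A\xi(B_i)\}.
\]
In view of \eqref{extr} we have $\|\sigma\|\simeq A\|\xi\|$. We can also write $\nu'=C_0b\sigma$, where $|b|\le1$ and $|\int b\,d\sigma|\ge\delta\|\sigma\|$. The constants $C_0$ and $\delta$ do not depend on $\lambda$.

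If $s\ge r_j$ and $z_i\in B(z_j,s)$, then $r_i+\rho_{ij}\le2s$. Therefore
\begin{equation}\label{sgrowth}
\sigma(B(z_j,s))\lesssim A\,\xi(B(z_j,2s))\lesssim\lambda s^n,\qquad s\ge r_j .
\end{equation}

\emph{Step 3: potentials of $\nu'$.} Let $W_j=\max_{K\in\K}\sup_{t\ge r_j}|K_t\nu'(z_j)|$. For $t\ge r_j$ we have
\[
K_t\nu'(z_j)=\nu(K_t(z_j,\cdot))-\sum_i\nu\big(\varphi_i\cdot(K_t(z_j,\cdot)-K_t(z_j,z_i))\big).
\]
If $t+\rho_{ij}\ge8r_i$, we estimate the $i$-th term by Lemma~\ref{L4}(2). Otherwise $r_j+\rho_{ij}<8r_i$. In this case the term is $O(1)$, by Lemma~\ref{L4}(1) and because $|K_t(z_j,z_i)|\le r_i^{-n}$. Thus
\[
W_j\lesssim1+\sum_i\frac{m_ir_i^\alpha}{(r_i+\rho_{ij})^{n+\alpha}}+\#\{i\colon r_j+\rho_{ij}<8r_i\}.
\]
We multiply by $m_j$ and sum over $j$. For the middle term we use \eqref{sgrowth} and \eqref{tail}. For the last one we use $m_j\lesssim A\xi(B_j)$, the disjointness of the balls, and \eqref{balls}. This gives
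\[
\sum_jm_jW_j\lesssim\lambda\|\sigma\|+A\sum_i\xi(8B_i)\lesssim\lambda\|\sigma\| .
\]
Call $z_j$ \emph{good} if it is not dense and $W_j\le\lambda^2$. By the last estimate and \eqref{dense}, the other centers have total $\sigma$-measure $O(\|\sigma\|/\lambda)$. We now fix $\lambda$ so that this is at most $\delta\|\sigma\|/8$.

\emph{Step 4: passage to $\wh X$.} Let $z_i^*$ be a good center nearest to $z_i$. Put $d_i=r_i$ if $z_i$ is good, and $d_i=\rho(z_i,z_i^*)$ otherwise. Then $d_i$ is at least the radius of each of the selected balls centered at $z_i$ and $z_i^*$. Moreover, $d_i\le\rho(z_i,z)$ for every good center $z\ne z_i$. Let $\eta_i$ be the normalized Lebesgue measure on $\{d_i/20\le|v|\le d_i/10\}\subset\mathbb R^D$, and put
\[
\wh\sigma=\sum_im_i\,\delta_{z_i}\otimes\eta_i,\qquad b(z_i,v)=b(z_i).
\]

The measure $\wh\sigma$ satisfies \eqref{growth} up to a constant factor. Indeed, consider a ball of radius $s$ in $\wh X$. If it meets the support of only the $i$-th summand, its measure is $O(m_i\min\{1,(s/d_i)^D\})=O(s^n)$. If it meets the supports of the $j$-th summand and of another one, then $r_j\le2s$, and \eqref{sgrowth} applies.

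Next, let $(z_j,v)\in\operatorname{supp}\wh\sigma$, $K\in\K$, $t>0$ and $s=\max\{t,d_j\}$. Then
\[
C_0\wh K_t(b\wh\sigma)(z_j,v)=\sum_{i\ne j}K(z_j,z_i)\,w_i\,\nu(\varphi_i),\qquad
w_i=\chi\Big(\frac{\rho_{ij}}t\Big)\int\chi\Big(\frac{\rho_{ij}}{|v|+|w|}\Big)d\eta_i(w).
\]
We have $w_i=0$ if $\rho_{ij}<s/20$. If $R=\rho(z_i,z_j^*)\ge10s$, then $\rho_{ij}\ge9R/10$ and $|v|+|w|\le R/5$, so $w_i=1$. By \eqref{comp} and \eqref{sgrowth} the sum equals $K_s\nu'(z_j^*)+O(1)$. Since $z_j^*$ is good, it is $O(1)$.

The family $\K$ is closed under transposition, so Theorem~\ref{T1} applies on $\wh X$. It provides a set $G$ with $\wh\sigma(G)\ge\delta\|\sigma\|/4$ such that every $\wh K$, $K\in\K$, has norm $O(1)$ on $L^2(\wh\sigma|_G)$.

The points $(z_j,v)\in G\cap\operatorname{supp}\wh\sigma$ with $z_j$ good have total measure at least $\delta\|\sigma\|/8$. For such a point, the choice of $r_j$ in Step~1 gives $k$, $K$ and $t\ge r_j$ with $|\wh K_t\xi_k(z_j)|>1/4$. As $|v|\le t$, estimate \eqref{comp} yields
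\[
|\wh K_t\xi_k(z_j,v)|>1/4-O(\theta)>1/8 .
\]
We apply Proposition~\ref{P1} to $\wh\sigma|_G$ and to each $\wh K$ and $\xi_k$, and obtain $\|\sigma\|\lesssim\sum_k\|\xi_k\|=\|\xi\|$. Since $\|\sigma\|\simeq A\|\xi\|$, we conclude that $A\lesssim1$.
\end{proof}

\subsection{Proof of Theorem 2}
Lemmas~\ref{L5} and~\ref{L6} give $\gamma\lesssim\beta\lesssim\gamma_+\le\gamma$ on compact sets. Statements (a) and (b) follow, because they hold for $\beta$ by its definition.

Let $\mu$ be a non-zero admissible positive measure on $E$. By Theorem~\ref{T1} with $b=1$, there is a set $G$ with $\mu(G)\ge\mu(E)/4$ such that a fixed multiple of $\mu|_G$ competes in the definition of $\gamma_{\rm op}(E)$. Hence $\gamma_+\lesssim\gamma_{\rm op}$. Conversely, suppose that $\mu$ competes for $\gamma_{\rm op}(E)$. Proposition~\ref{P1}, applied on $\wh X$, gives $\mu(\{U\xi>1\})\lesssim\|\xi\|$ for every $\xi$. Hence $\gamma_{\rm op}\lesssim\beta$.

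Finally, suppose that $E$ carries an admissible $\nu\ne0$. Every function in $\mathcal H$ agrees near $E$ with a multiple of a bump, so $\nu(\varphi)\ne0$ for some bump $\varphi$. By Lemma~\ref{L4}(1), $\gamma(E)>0$. The converse is clear. This proves (c) and finishes the proof of Theorem~\ref{T2}. \qed

\subsection{Additional examples}
Theorem~\ref{T2} applies, for instance, to the kernels $\pm\langle x-y,e\rangle/\|x-y\|^{n+1}$, $\|e\|=1$, on an infinite-dimensional Hilbert space, which is not geometrically doubling. In particular, on $\mathbb R^d$ the constants for these kernels do not depend on $d$.

We close with a Euclidean application. The cases $L=\bar\partial$, $m=0$ and $L=\Delta$, $m=1$ recover the comparability and semiadditivity theorems of \cite{To2} and \cite{Vo} for compact sets.

\begin{example}
Let $L$ be a homogeneous elliptic operator of order $q$ on $\mathbb R^d$ with constant complex coefficients. Let $m$ be an integer with $0\le m<q$ and $n=d-q+m>0$. For $|a|=m$ let $K^a$ be the inverse Fourier transform of $(i\zeta)^a/L(i\zeta)$, that is, the corresponding derivative of the fundamental solution. For compact $E$ put
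\[
\gamma_{L,m}(E)=\sup\big\{|S(1)|\colon S\in\mathcal D'(\mathbb R^d),\ \operatorname{supp}S\subset E,\ \|K^a*S\|_\infty\le1\text{ for }|a|=m\big\}.
\]
Then $\gamma_{L,m}\simeq\gamma_+\simeq\gamma_{\rm op}$, where the last two capacities refer to the kernels $\pm K^a(x-y)$. In particular, $\gamma_{L,m}$ is countably semiadditive. The constants depend only on $L$.
\end{example}

\begin{proof}
Each $K^a$ is smooth away from $0$, homogeneous of degree $-n$, and even or odd. After normalization, the kernels $\pm K^a(x-y)$ therefore form a family $\K$ as above, with $\alpha=1$.

Replace $\mathcal H$ by $C^\infty(\mathbb R^d)$, and require a bump on a ball of radius $r$ to satisfy $|\partial^c\varphi|\le r^{-|c|}$ for $|c|\le q$. Outside Lemma~\ref{L4}, the comparison of capacities used only that the bumps on $B$ are continuous, are bounded by $\mathbf 1_B$, and may be multiplied by unimodular constants. The proofs of Lemma~\ref{L4}(1) and (2) remain valid by the Leibniz rule, since $|\partial_y^cK_t(x,y)|\lesssim(t+|x-y|)^{-n-|c|}$.

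For Lemma~\ref{L4}(3) take smooth cutoffs $\psi_i$ equal to $1$ on $3B_i$ and vanishing outside $4B_i$, and put $\varphi_i=\psi_i\prod_{j<i}(1-\psi_j)$. The balls are disjoint, so a point $y$ lies in boundedly many $4B_j$ with radii in a given dyadic range. Hence $\sum_{j\le i,\ y\in4B_j}r_j^{-1}\lesssim r_i^{-1}$, and the Leibniz rule gives the required bounds for $\varphi_i$. Thus $\gamma\simeq\gamma_+\simeq\gamma_{\rm op}\simeq\beta$ holds for the smooth versions of the capacities as well.

Let $S$ compete in the definition of $\gamma_{L,m}(E)$. Write $L=\sum_{|a|=m}L_a\partial^a$, with $L_a$ homogeneous of order $q-m$. Then $S=\sum_aL_a(K^a*S)$, so $|S(\varphi)|\lesssim r^{d-(q-m)}=r^n$ for every bump $\varphi$ on a ball of radius $r$.

Let $\phi_t$ be a standard mollifier at scale $t$. Then $|K^a*\phi_t*S|\le1$ everywhere, and
\[
|\partial^c(K^a_t-K^a*\phi_t)(x)|\lesssim t\,(t+|x|)^{-n-1-|c|}.
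\]
Decomposing this difference into dyadic annuli and using the estimate for bumps, we get $|K^a_t*S|\lesssim1$. Hence a fixed multiple of $S$ is admissible, and $\gamma_{L,m}\lesssim\gamma$.

Conversely, let $\mu$ be an admissible positive measure on $E$. Since $n<d$, we have $K^a_t*\mu\to K^a*\mu$ in $L^1_{\rm loc}$ as $t\to0$. Therefore $\|K^a*\mu\|_\infty\lesssim1$, and $\gamma_+\lesssim\gamma_{L,m}$.
\end{proof}

\end{document}
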